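\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\mr}{\mathbb R}
\newcommand{\mc}{\mathbb C}
\newcommand{\mb}{\mathbb B}
\newcommand{\cb}{\overline{\mathbb B}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\renewcommand{\rho}{\varrho}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Fractal Weyl bounds for manifolds with cusps]{Fractal Weyl bounds for the resonances of hyperbolic manifolds with cusps}
\author{Claude}
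\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the resonances of geometrically finite hyperbolic manifolds. We prove the fractal Weyl upper bound in every dimension and for arbitrary cusps, and we lower its exponent to the right of half the dimension of the limit set. The proofs use perturbation determinants and summing norms in a Banach space of differentiable functions.
\end{abstract}

\maketitle

\section{Introduction}

The fractal Weyl law predicts that the density of resonances of a chaotic scattering system is governed by the dimension of its trapped set. Upper bounds of this kind go back to Sj\"ostrand \cite{Sj}. We mention \cite{LSZ} for the conjectured law and numerical evidence, and \cite{Bor} for an account of the case of hyperbolic surfaces.

The basic examples are the quotients
$$M=\Gamma\backslash\mathbb H^{n+1},\qquad n\geq 1,$$
where $\Gamma$ is a torsion-free, non-elementary, geometrically finite group of isometries. These assumptions are in force throughout. We write $\Lambda$ for the limit set of $\Gamma$ and $\delta$ for its critical exponent, which is the Hausdorff dimension of $\Lambda$ \cite{Sul84}. Guillarmou and Mazzeo \cite{GM} proved that the resolvent
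$$R(s)=(-\Delta-s(n-s))^{-1},\qquad \Re(s)>n/2,$$
continues meromorphically to $\mc$ as a map $C_c^\infty(M)\to C^\infty(M)$, with poles of finite rank. The poles are the \emph{resonances}, and the multiplicity of a resonance is the rank of the residue. Counting with multiplicity, we set
$$\cN(\sigma,T)=\#\{\text{resonances } s:\ \Re(s)\geq\sigma,\ |\Im(s)-T|\leq 1\}.$$
The fractal Weyl upper bound is the assertion that
\begin{equation}\label{fw}
\cN(\sigma,T)=O(T^\delta)\quad\text{as } T\to\infty,\ \text{for every }\sigma\in\mr .
\end{equation}

If $M$ has no cusps, this bound is known. After work of Zworski on surfaces \cite{Zw}, it was proved for Schottky groups by Guillop\'e, Lin and Zworski \cite{GLZ} and for all convex cocompact groups by Datchev and Dyatlov \cite{DD}. For $\sigma>\delta/2$ the exponent can be lowered, as shown by Naud \cite{Naud} for surfaces and by Dyatlov \cite{Dy} in all dimensions. See \cite{So} for a further improvement on surfaces.

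Much less is known if $M$ has cusps and infinite volume. The trapped set is then not compact, and the hyperbolicity of the dynamics degenerates at the parabolic fixed points. The general counting bounds of Guillop\'e and Zworski \cite{GZ} and of Borthwick and Guillarmou \cite{BG} do not involve $\delta$. The only fractal bound known to us is due to Naud, Pohl and Soares \cite{NPS}. It concerns finite covers of Hecke triangle surfaces and gives \eqref{fw} up to a factor $O(T^\eps)$. To our knowledge, \eqref{fw} has remained open in the presence of cusps, even for surfaces.

In this paper we prove \eqref{fw} for all $M$, without any loss and without conditions on the ranks or the holonomy of the cusps. We also obtain a smaller exponent for every $\sigma>\delta/2$.

Our method is adapted from Hansmann's work \cite{H2} on a different question, the eigenvalues of Schr\"odinger operators in $L_p$ of the hyperbolic plane. There the spectral points are identified with the zeros of a perturbation determinant on a Banach space, and this determinant is controlled by summing norms. We apply this idea to a transfer operator on a space with a supremum norm. In such a space each branch of the operator can be estimated separately, which is what makes the cusps tractable.

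\section{Main results}

The facts about geometrically finite groups and summing operators that we use are stated in the appendix.

\subsection{The fractal Weyl bound}

We begin with a result that is valid in every vertical strip.

\begin{thm}\label{thm1}
For every $\sigma\in\mr$ there is $C=C(\Gamma,\sigma)$ such that
$$\cN(\sigma,T)\leq C\,T^{\delta},\qquad T\geq 1 .$$
\end{thm}

In particular, $M$ has $O(T^{1+\delta})$ resonances with $\Re(s)\geq\sigma$ and $|s|\leq T$.

\begin{rem}
For compact $M$ we have $\delta=n$, and Weyl's law shows that the exponent cannot be lowered. For infinite volume, a matching lower bound is the other half of the fractal Weyl conjecture. We prove no lower bounds here.
\end{rem}

\subsection{Resonances to the right of $\delta/2$}

Let $\kappa$ be the largest rank of a cusp of $M$, with $\kappa=0$ if there are no cusps. We always have $\delta>\kappa/2$. Since all non-real resonances satisfy $\Re(s)\leq n/2$, only $\sigma\leq n/2$ is of interest.

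\begin{thm}\label{thm2}
Suppose that $M$ has cusps and let $\delta/2<\sigma\leq n/2$. Put
$$\alpha=2\sigma-\delta>0,\qquad \beta=\delta-\kappa/2>0 .$$
Then for every $\eps>0$ there is $C=C(\Gamma,\sigma,\eps)$ such that
$$\cN(\sigma,T)\leq C\,T^{\,\delta-\frac{\alpha\beta}{\alpha+\beta}+\eps},\qquad T\geq 1 .$$
\end{thm}

So if the order $T^\delta$ is attained in some strip, then almost all of the resonances counted lie to the left of any line $\Re(s)=\sigma>\delta/2$.

\begin{rem}
Without cusps our proof gives the exponent $\delta-\alpha+\eps$, which is the one found in \cite{Dy}. We do not know whether the dependence on $\kappa$ in Theorem \ref{thm2} is necessary.
\end{rem}

\subsection{The proofs and the plan of the paper}

We express the resolvent through $(1-L(s))^{-1}$, where $L(s)$ is a transfer operator built from a smooth partition of unity. No Markov coding and no zeta function are needed. For $\Im(s)$ near $T$ we split $L(s)$ into an operator of norm at most $1/2$ and pieces of finite rank. The resonances are then among the zeros of a determinant, which we estimate with $2$-summing norms.

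Besides \cite{H2}, we use several earlier ideas. Determinants and finite rank reductions in Banach spaces are developed in \cite{H1,DHHK}. Poincar\'e series are continued by transfer operators in \cite{PS}. Function spaces adapted to the scale $1/T$ appear in \cite{GLZ}, and our weight is an escape function in the sense of \cite{Sj,DD}. Summing over a parabolic subgroup and subtracting a Taylor polynomial is the device of \cite{Ma,NPS}. Passing to longer branches and a regularized determinant when $\sigma>\delta/2$ follows \cite{Naud,Dy}.

Section \ref{s:op} introduces the operators and Section \ref{s:est} contains the norm and rank estimates. An abstract determinant estimate is proved in Section \ref{s:det} and applied in Section \ref{s:proof}.

\section{The operators}\label{s:op}

We write $a\lesssim b$ for $a\leq Cb$, and $a\asymp b$ if also $b\lesssim a$. Constants may depend on $\Gamma$ and on orders of derivatives. They never depend on the group element under consideration, nor on the parameters $\rho$ and $T$ below.

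\subsection{M\"obius transformations}

We use the ball model $\mb\subset\mr^{n+1}$. The hyperbolic distance is $d$, while $\dist$ and the balls $B(x,t)\subset\cb$ are Euclidean. For $\gamma\in\Gamma$ let $|\gamma'|$ be the conformal factor, and set
$$r_\gamma=|\gamma'(0)|=1-|\gamma0|^2\asymp e^{-d(0,\gamma0)},\qquad [x]_\gamma^2=1-2\langle x,\gamma^{-1}0\rangle+|x|^2|\gamma^{-1}0|^2 .$$
For $x,y\in\cb$ we have, with an orthogonal matrix $U_\gamma$ (see \cite{Ahl}),
\begin{gather}
|\gamma'(x)|=\frac{r_\gamma}{[x]_\gamma^2},\qquad \gamma x-\gamma0=r_\gamma U_\gamma\frac{x-|x|^2\gamma^{-1}0}{[x]_\gamma^2},\label{mob1}\\
|\gamma x-\gamma y|^2=|\gamma'(x)||\gamma'(y)||x-y|^2,\qquad 1-|\gamma x|^2=|\gamma'(x)|(1-|x|^2).\label{mob2}
\end{gather}
The function $[x]_\gamma$ is $1$-Lipschitz, and $\max(|x-\gamma^{-1}0|,r_\gamma/2)\leq[x]_\gamma\leq2$. Hence $r_\gamma/4\leq|\gamma'|\leq4/r_\gamma$ on $\cb$, and the derivatives of $\gamma$ and $\log|\gamma'|$ of any fixed order are $O(r_\gamma^{-C})$. Better bounds hold on the sets
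$$D_\gamma(c)=\{x\in\cb:[x]_\gamma\geq c\}=\{x\in\cb:|\gamma'(x)|\leq c^{-2}r_\gamma\}.$$

\begin{lemma}\label{l:dist}
Fix $c>0$. For $x,y\in D_\gamma(c)$ and $j\geq1$,
\begin{gather*}
|\gamma'(x)|\asymp r_\gamma,\qquad |\gamma x-\gamma0|+|\nabla^j\gamma(x)|\lesssim r_\gamma,\qquad \big|\nabla^j\log|\gamma'|(x)\big|\lesssim1,\\
|\gamma x-\gamma y|\lesssim r_\gamma|x-y|,\qquad \dist(\gamma x,\Lambda)\lesssim r_\gamma\dist(x,\Lambda).
\end{gather*}
\end{lemma}

\begin{proof}
Only the last bound is not immediate from \eqref{mob1} and \eqref{mob2}. If $\dist(x,\Lambda)\leq c/2$, a nearest limit point lies in $D_\gamma(c/2)$, and we use \eqref{mob2}. Otherwise we note that one of two fixed limit points lies in $D_\gamma(c')$, where $2c'$ is their distance. So \eqref{mob2} gives $\dist(\gamma x,\Lambda)\lesssim r_\gamma$.
\end{proof}

\subsection{The limit set}

We use the notation of (G1)--(G3) in the appendix. After a conjugation, $0$ lies in the convex hull of $\Lambda$ and outside the horoballs $H_p$. Fix $\ell_0$ such that all points with these two properties are within distance $\ell_0$ of $\Gamma0$. Let $\cQ$ be the set of parabolic points $q$ with $d(0,H_q)\leq\ell_0$. It is finite, because the horoballs are disjoint. We also fix two small closed balls $K,K'\subset\mb$ which inject into $M$ and satisfy $K'\cap\Gamma K=\emptyset$.

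Let $q\in\cQ$ have rank $k$. A \emph{tube} at $q$ is a set
$$\{q\}\cup\{x\in\cb\setminus\{q\}:\dist(\tau_qx,\mr^k)\leq D\}.$$
The orbit $\Gamma0$ lies in the convex hull and outside $H_q$. By (G2) it is therefore contained in a tube, and then so is $\Gamma K$. The group $\Gamma_q$ acts properly and cocompactly on each tube with $q$ removed. Hence there is $\varphi_q\in C^\infty(\cb)$, vanishing near $q$, with
\begin{equation}\label{phi}
\sum_{\pi\in\Gamma_q}\varphi_q(\pi y)=1,\qquad y\in\Gamma K .
\end{equation}
We fix a tube $\cT_q$ containing $\Lambda$ and $\supp\varphi_q$. Since $|\pi'(q)|=1$, formula \eqref{mob2} gives
\begin{equation}\label{par}
|\pi x-q|=|\pi'(x)|^{1/2}|x-q|,\qquad |\pi0-q|=|\pi^{-1}0-q|=r_\pi^{1/2},\qquad \pi\in\Gamma_q .
\end{equation}

\begin{lemma}\label{l:dich}
There are $c_0>0$ and $C_0\geq1$ with the following property. For $\xi\in\Lambda$ and $0<u\leq1$ there is $g\in\Gamma$ such that $g^{-1}\xi\in D_g(c_0)$, $r_g\geq u/C_0$, and
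$$r_g\leq C_0u\qquad\text{or}\qquad|g^{-1}\xi-q|\leq C_0(u/r_g)^{1/2}\ \text{ for some }q\in\cQ .$$
\end{lemma}

\begin{proof}
Let $z=(1-u)\xi$ and let $z_0$ be the last point of $[0,z]$ outside the horoballs. Choose $g$ with $d(z_0,g0)\leq\ell_0$. Then $r_g\asymp1-|z_0|\geq u$. The geodesic ray from $g^{-1}0$ to $g^{-1}\xi$ passes through $g^{-1}z_0$ and is at most a semicircle. So $|g^{-1}0-g^{-1}\xi|\geq1-|g^{-1}z_0|\geq c_0$.

If $z_0=z$, then $r_g\asymp u$. Otherwise $(z_0,z]$ lies in one horoball $H_{gq}$, with $q\in\cQ$. Its length $\ell$ satisfies $e^{-\ell}\asymp u/r_g$. Apply $\tau_qg^{-1}$. The resulting geodesic enters $\{\text{height}>1\}$ at a point of a fixed bounded set and stays there for time at least $\ell$. It is thus vertical, or a semicircle of radius at least $\cosh(\ell/2)$. In both cases $|g^{-1}\xi-q|\lesssim e^{-\ell/2}$.
\end{proof}

The next lemma is a quantitative form of the fact that $\Lambda$ has box dimension $\delta$, see \cite{SU}.

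\begin{lemma}\label{l:cover}
Fix $c,C_1>0$ and let $0<u\leq\rho\leq1$.
\begin{enumerate}
\item[(i)] The union of the sets $g\big(\cT_q\cap D_g(c)\cap B(q,C_1(u/r_g)^{1/2})\big)$, over $q\in\cQ$ and $g\in\Gamma$ with $r_g\geq\rho$, can be covered by $O(\rho^{-\delta}(\rho/u)^{\kappa/2})$ balls of radius $u$.
\item[(ii)] $\Lambda$ can be covered by $O(u^{-\delta})$ balls of radius $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On the closed half-space we have $|\tau_q^{-1}z-q|^2\asymp|(\tau_q^{-1})'(z)|\asymp(1+|z|)^{-2}$. So $\cT_q\cap B(q,t)$ lies within $O(t^2)$ of the $k$-dimensional sphere $\tau_q^{-1}(\mr^k\cup\{\infty\})$. For $t\lesssim1$ it can therefore be covered by $O(t^{-k})$ balls of radius $t^2$. By Lemma \ref{l:dist}, the set belonging to $(g,q)$ is covered by $O((r_g/u)^{\kappa/2})$ balls of radius $u$. Now sum over $g$, using \eqref{sums} and $\kappa/2<\delta$.

(ii) Apply Lemma \ref{l:dich}. If $r_g\leq C_0u$, then $|\xi-g0|\lesssim u$, and (G3) leaves $O(u^{-\delta})$ choices for $g$. The remaining points $\xi$ are covered by (i) with $\rho=u$.
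\end{proof}

\subsection{The transfer operator}

Let $0<\rho\leq1$ and $\eps_0=c_0/(16C_0)$. Take a maximal $\eps_0\rho$-separated set $\{\xi_l\}\subset\Lambda$. It has $O(\rho^{-\delta})$ elements. Choose $\chi_l\in C^\infty(\cb)$ with
$$\supp\chi_l\subset B(\xi_l,2\eps_0\rho),\qquad|\nabla^j\chi_l|\lesssim\rho^{-j},\qquad\psi:=1-\sum_l\chi_l=0\ \text{ near }\Lambda .$$
Let $g_l$ be given by Lemma \ref{l:dich} for $\xi=\xi_l$ and $u=\rho$. A constant $C_2\geq C_0$ will be fixed in the next proof.
\begin{enumerate}
\item[-] If $r_{g_l}\leq C_2\rho$, we call $l$ \emph{regular} and put $a_{l,\gamma}=\chi_l\circ\gamma$ for $\gamma=g_l$.
\item[-] Otherwise we call $l$ \emph{cuspidal}. The lemma then provides $q=q_l\in\cQ$, and we put $a_{l,\gamma}=\varphi_q\cdot(\chi_l\circ\gamma)$ for $\gamma\in g_l\Gamma_q$.
\end{enumerate}
A \emph{branch} is one of these pairs $b=(l,\gamma)$ with $a_b\not\equiv0$. We write $\gamma_b=\gamma$ and $r_b=r_\gamma$.

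\begin{prop}\label{p:branch}
There are $c,r_1>0$, independent of $\rho$, such that the following holds.
\begin{enumerate}
\item[(i)] Every branch satisfies $r_b\lesssim\rho$, $\supp a_b\subset D_{\gamma_b}(c)$ and $|\nabla^ja_b|\lesssim1$ for $j\geq0$. Every $\gamma\in\Gamma$ occurs in $O(1)$ branches.
\item[(ii)] $\sum_ba_b(\gamma_b^{-1}y)=1-\psi(y)$ for $y\in\Gamma K$.
\item[(iii)] Let $l$ be cuspidal, $g=g_l$, $q=q_l$ and $\gamma=g\pi$ with $\pi\in\Gamma_q$. If $(l,\gamma)$ is a branch, then $r_\pi\leq r_1$. Whenever $r_\pi\leq r_1$, we have $r_\gamma\asymp r_gr_\pi$, $\supp\varphi_q\subset D_\gamma(c)$ and
$$\pi(\supp\varphi_q)\subset\cT_q\cap D_g(c)\cap B(q,Cr_\pi^{1/2}),\qquad\gamma(\supp\varphi_q)\subset B(gq,Cr_\gamma^{1/2}).$$
\end{enumerate}
\end{prop}

\begin{proof}
Let $g=g_l$. Since $g^{-1}$ is $4/r_g$-Lipschitz,
$$g^{-1}(\supp\chi_l)\subset B(g^{-1}\xi_l,8\eps_0\rho/r_g)\subset D_g(c_0/2).$$
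This gives the first two claims of (i) for regular $l$.

Let $l$ be cuspidal. Then $g^{-1}(\supp\chi_l)\subset B(q,C(\rho/r_g)^{1/2})$. If $C_2$ is large, we also have $B(q,c_0/4)\subset D_g(c_0/2)$. By \eqref{par} we can choose $r_1$ and $c'$ such that, for $r_\pi\leq r_1$,
$$\supp\varphi_q\subset D_\pi(c'),\qquad\pi(\supp\varphi_q\cup\{0\})\subset B(q,Cr_\pi^{1/2})\subset B(q,c_0/4).$$
The chain rule and Lemma \ref{l:dist} now give the last sentence of (iii). If $(l,g\pi)$ is a branch, then $\pi x\in g^{-1}(\supp\chi_l)$ for some $x\in\supp\varphi_q$. As $|\pi'|\geq r_\pi/4$, formula \eqref{par} yields $r_\pi\lesssim\rho/r_g\leq1/C_2$. So $r_\pi\leq r_1$ for large $C_2$, and $r_{g\pi}\lesssim\rho$.

The bounds on $\nabla^ja_b$ follow from Lemma \ref{l:dist} and $r_b\lesssim\rho$. If $(l,\gamma)$ is a branch, then $|\xi_l-\gamma0|\lesssim\rho$, which leaves $O(1)$ choices for $l$. Finally, (ii) follows from \eqref{phi}.
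\end{proof}

For $\Re(s)>n$ and $f\in C(\cb)$ we define
$$L_b(s)f=a_b\,|\gamma_b'|^s\,f\circ\gamma_b,\qquad L(s)=\sum_bL_b(s),\qquad P_sf(y)=\sum_{\gamma\in\Gamma}|\gamma'(y)|^sf(\gamma y),$$
where $y\in K$. By \eqref{sums} these series converge absolutely. Substituting $\gamma_b\gamma\mapsto\gamma$ and using Proposition \ref{p:branch} (ii), we find $P_sL(s)f=P_s((1-\psi)f)$. That is,
\begin{equation}\label{key}
P_s(1-L(s))f=P_s(\psi f).
\end{equation}
Only finitely many translates of $K$ meet $\supp\psi$. So the right-hand side is a finite sum, which is entire in $s$.

\subsection{The resolvent}

The Green function of $\mb$ is (see \cite{GZ2})
$$G_s(x,y)=c(s)(\cosh d)^{-s}\,{}_2F_1\Big(\frac s2,\frac{s+1}2;s-\frac n2+1;\frac1{\cosh^2d}\Big),\qquad d=d(x,y),$$
where $c(s)$ is holomorphic off the real axis. Moreover,
$$\cosh d=1+\frac{2|x-y|^2}{(1-|x|^2)(1-|y|^2)} .$$
Fix $\tilde\chi\in C^\infty(\cb)$ with $\tilde\chi=0$ near $K'$ and $\tilde\chi=1$ on $\Gamma K$. For $x\in K'$ the function
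$$f_{s,x}(y)=\tilde\chi(y)(1-|y|^2)^{-s}G_s(x,y)$$
then belongs to $C^\infty(\cb)$. It depends continuously on $x$ and holomorphically on $s\in\mc\setminus\mr$. For $\Re(s)>n$ the kernel of $R(s)$ is $\sum_\gamma G_s(x,\gamma y)$. Thus \eqref{mob2} gives
\begin{equation}\label{res}
R(s;x,y)=(1-|y|^2)^sP_sf_{s,x}(y),\qquad x\in K',\ y\in K .
\end{equation}

\section{Norm and rank estimates}\label{s:est}

Fix $\sigma'<n/2$, $\eta\in(0,1/4)$ and an integer $N$ with
\begin{equation}\label{N}
\sigma'+\eta N\geq2n+1 .
\end{equation}
From now on constants may also depend on these three numbers. For large $T$ we put
$$h=1/T,\qquad s_0=n+1+iT,\qquad\Omega_T=\{s:\sigma'<\Re(s)<n+2,\ |\Im(s)-T|<2\}.$$
Then $h|s|\leq2$ on $\Omega_T$. Our Banach space is $X=C^N(\cb)$ with the norm
$$\|f\|=\max_{0\leq j\leq N}\sup_{x\in\cb}\frac{h^j|\nabla^jf(x)|}{w(x)},\qquad w(x)=\Big(1+\frac{\dist(x,\Lambda)}h\Big)^N .$$
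Note that $w(x)\asymp w(y)$ if $|x-y|\lesssim h$. We write $J_yf$ for the Taylor polynomial of $f$ at $y$ of degree $N-1$.

\subsection{Single branches}

\begin{lemma}\label{l:one}
Let $s\in\Omega_T$, $\gamma\in\Gamma$ and $r=r_\gamma$. Suppose that $\supp a\subset D_\gamma(c)$ and $|\nabla^ja|\lesssim1$ for $j\leq N$. Then for $x\in\supp a$ we have $w(\gamma x)\lesssim w(x)$ and
$$\max_{i\leq N}h^i\big|\nabla^i(a|\gamma'|^sf\circ\gamma)(x)\big|\lesssim r^{\Re(s)}\sum_{j=0}^N(rh)^j|\nabla^jf(\gamma x)| .$$
In particular, $\|L_b(s)\|\lesssim r_b^{\Re(s)}$.
\end{lemma}

\begin{proof}
Lemma \ref{l:dist} gives the bound on $w$. Together with $h|s|\leq2$ it also gives $h^i|\nabla^i(a|\gamma'|^s)|\lesssim r^{\Re(s)}$ and $|\nabla^i(f\circ\gamma)(x)|\lesssim\sum_{j\leq i}r^j|\nabla^jf(\gamma x)|$. Now use the product rule.
\end{proof}

\begin{lemma}\label{l:Q}
Let $0<u\leq h$ and suppose that $E\subset\cb$ is covered by $m$ balls of radius $u$. Then there is an operator $Q=Q_{E,u}$ on $X$, of rank $O(m)$, such that for $0\leq j\leq N$
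\begin{align*}
u^j|\nabla^jQf(y)|&\lesssim w(y)\|f\|,&&y\in\cb,\\
h^j|\nabla^j(f-Qf)(y)|&\lesssim(u/h)^{N-j}w(y)\|f\|,&&y\in E .
\end{align*}
\end{lemma}

\begin{proof}
Let $(\zeta_\nu)$ be a smooth partition of unity of $\mr^{n+1}$ adapted to a grid of mesh $u$. Keep the $O(m)$ indices for which $\supp\zeta_\nu$ contains a point $y_\nu\in E$, and set $Qf=\sum\zeta_\nu J_{y_\nu}f$. The first bound follows from $|\nabla^j\zeta_\nu|\lesssim u^{-j}$ and $u\leq h$. Near a point of $E$ we have $f-Qf=\sum\zeta_\nu(f-J_{y_\nu}f)$. On $\supp\zeta_\nu\cap\cb$, Taylor's formula gives $|\nabla^j(f-J_{y_\nu}f)|\lesssim u^{N-j}h^{-N}w\|f\|$. This proves the second bound.
\end{proof}

Thanks to the weight, a branch needs to be approximated only on the set
$$E_b=\gamma_b\big(\{x\in\supp a_b:\dist(x,\Lambda)\leq hr_b^{-\eta}\}\big).$$

\begin{lemma}\label{l:approx}
Let $r_bh\leq u\leq r_b^\eta h$, $E\supset E_b$ and $Q=Q_{E,u}$. Then for $s\in\Omega_T$
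$$\|L_b(s)Q\|\lesssim r_b^{\Re(s)},\qquad\|L_b(s)(1-Q)\|\lesssim r_b^{2n+1} .$$
\end{lemma}

\begin{proof}
Write $r=r_b$ and $\gamma=\gamma_b$. The first bound follows from Lemmas \ref{l:one} and \ref{l:Q}, because $rh\leq u$. For the second, let $x\in\supp a_b$ and
$$S(x)=\sum_{j=0}^N(rh)^j|\nabla^j(f-Qf)(\gamma x)| .$$
If $\dist(x,\Lambda)\leq hr^{-\eta}$, then $\gamma x\in E$, so
$$S(x)\lesssim\sum_jr^jr^{\eta(N-j)}w(\gamma x)\|f\|\lesssim r^{\eta N}w(x)\|f\| .$$
If $t=\dist(x,\Lambda)>hr^{-\eta}$, we use $S(x)\lesssim w(\gamma x)\|f\|$ and
$$\frac{w(\gamma x)}{w(x)}\leq\Big(\frac{h+Crt}{h+t}\Big)^N\leq(r^\eta+Cr)^N\lesssim r^{\eta N}.$$
Lemma \ref{l:one} and \eqref{N} complete the proof.
\end{proof}

\subsection{Sums over a cusp}

The series $L(s)$ can diverge in the left part of $\Omega_T$. The following lemma provides the continuation. Only finitely many characters of the cusp group enter its proof, so no Diophantine condition is needed.

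\begin{lemma}\label{l:cusp}
Let $q\in\cQ$. There is $N'$ such that the operators
$$\mathcal E_q(s):C^{N'}(\cb)\to C^N(\cb),\qquad\mathcal E_q(s)f=\varphi_q\sum_{\pi\in\Gamma_q}|\pi'|^sf\circ\pi,\qquad\Re(s)>n,$$
continue holomorphically to $\{\sigma'<\Re(s)<n+2,\ \Im(s)>1\}$, with norm $O(|s|^C)$.
\end{lemma}

\begin{proof}
Write $\tau=\tau_q$. It suffices to sum over one coset $\{\pi_v\pi_0:v\in\mathcal V\}$ of the subgroup in (G2), and we may omit finitely many $v$. For $x\in\supp\varphi_q$ the point $z=\tau\pi_0x$ lies in a fixed half-ball centred at $0$. Let $\iota\zeta=\zeta/|\zeta|^2$ and $\mu=\tau^{-1}\iota$. The map $\mu$ is smooth near $0$. Put
$$\Phi=|\mu'|^sf\circ\mu,\qquad\tilde z=O_vz,\qquad t=1/|v|,\qquad\omega=v/|v| .$$
The term of index $v$ is $\varphi_q(x)|\tau'(x)|^s$ times
$$|v+\tilde z|^{-2s}\,\Phi(\iota(v+\tilde z))=t^{2s}\,|\omega+t\tilde z|^{-2s}\,\Phi\big(t\,\iota(\omega+t\tilde z)\big).$$

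Choose $j_0\geq1$ with $2\sigma'+j_0>k$ and let $N'=N+j_0$. Taylor's formula in $t$ turns the last expression into $\sum_{j<j_0}t^{2s+j}p_j(\omega,\tilde z)$ plus a remainder. The $p_j$ are polynomials of bounded degree. Their coefficients are entire in $s$, linear in $f$ and $O(|s|^C\|f\|_{C^{N'}})$. The remainder and its $z$-derivatives up to order $N$ are $O(|s|^Ct^{2\Re(s)+j_0}\|f\|_{C^{N'}})$, so it can be summed over $v$.

The matrices $O_v$ are simultaneously diagonalizable over $\mc$. Hence a polynomial in $O_vz$ is a finite sum of polynomials in $z$ multiplied by characters $e^{i\langle\vartheta,v\rangle}$ of $\mathcal V$. We are left with finitely many series
$$\sum_{v\in\mathcal V\setminus\{0\}}e^{i\langle\vartheta,v\rangle}p(v)|v|^{-u},\qquad u\in2s+\mathbb Z,$$
where $p$ is a monomial, say of degree $m$.

Let $\chi$ be smooth, with $\chi=0$ near $0$ and $\chi(t)=1$ for $t\geq\min_{\mathcal V\setminus\{0\}}|v|$. Put $F_u(v)=\chi(|v|)p(v)|v|^{-u}$. For large $\Re(u)$, Poisson summation expresses our series as a multiple of $\sum\widehat F_u(\lambda)$, where $\lambda$ runs over a translate of the dual lattice. For $\lambda\neq0$ we use $\widehat F_u(\lambda)=|\lambda|^{-2j}\widehat{(-\Delta)^jF_u}(\lambda)$. This is holomorphic for $\Re(u)>m+k-2j$ and is $O((1+|u|)^{2j}|\lambda|^{-2j})$ in closed strips within this half-plane. For large $j$ these terms can be summed. If $\lambda=0$ occurs, it contributes a multiple of
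$$\int_0^\infty\chi(t)t^{m+k-1-u}\,dt=\frac1{u-m-k}\int_0^\infty\chi'(t)t^{m+k-u}\,dt,$$
which is holomorphic and bounded in our region.
\end{proof}

\subsection{Splitting the transfer operator}

\begin{prop}\label{p:split}
There are $\rho_*,c_*>0$ such that the following holds for $\rho\leq\rho_*$ and $h\leq c_*\rho$. As an operator on $X$, $L(s)$ continues holomorphically to $\Omega_T$, and
$$L(s)=Z(s)+F(s),\qquad F(s)=\sum_{r_b\geq h}F_b(s)+F_*(s),$$
where all terms are holomorphic and
\begin{align}
\|Z(s)\|&\leq1/2,&\|L(s_0)\|&\leq1/2,\label{small}\\
\rank F_b(s)&\lesssim h^{-\delta}r_b^{(1-\eta)\delta},&\|F_b(s)\|&\lesssim r_b^{\Re(s)},\label{Fb}\\
\rank F_*(s)&\lesssim h^{-\delta-4\eta(n+1)}(h/\rho)^{\delta-\kappa/2},&\|F_*(s)\|&\leq h^{-C}.\label{Fs}
\end{align}
Moreover, $F(s)=B_0(s)A$ with a fixed bounded operator $A:X\to\mc^m$ and a holomorphic family $B_0(s):\mc^m\to X$. If $M$ has no cusps, then $F_*=0$.
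\end{prop}

\begin{proof}
Taking $c_*\leq1/C_0$, we have $r_b\geq h$ for all regular branches. We distinguish three ranges of $r_b$.

(i) \emph{Branches with $r=r_b\geq h$.} Let $u=r^\eta h$. Then $hr^{-\eta}\leq u/r\leq1$. By Lemma \ref{l:cover} (ii), the $hr^{-\eta}$-neighbourhood of $\Lambda$ is covered by $O((u/r)^{-\delta})$ balls of radius $u/r$. By Lemma \ref{l:dist}, $E_b$ is therefore covered by $O(h^{-\delta}r^{(1-\eta)\delta})$ balls of radius $u$. We put $F_b=L_bQ_{E_b,u}$ and add $L_b-F_b$ to $Z$. Lemma \ref{l:approx} gives \eqref{Fb}.

(ii) \emph{Branches with $h^4\leq r_b<h$.} Let $E$ be the union of their sets $\gamma_b(\supp a_b)$. By Proposition \ref{p:branch} (iii) and Lemma \ref{l:cover} (i), $E$ is covered by $O(\rho^{-\delta}(\rho/h)^{\kappa/2})$ balls of radius $h$. For balls of radius $u=h^{1+4\eta}$ we need $O(h^{-4\eta(n+1)})$ times as many. Since $r_bh\leq u\leq r_b^\eta h$, Lemma \ref{l:approx} applies to all these branches with the same $Q=Q_{E,u}$. We add $\sum_bL_b(1-Q)$ to $Z$ and $(\sum_bL_b)Q$ to $F_*$. There are $O(h^{-4\delta})$ such branches, so the latter operator satisfies \eqref{Fs}.

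(iii) \emph{Branches with $r_b<h^4$.} Fix a cuspidal $l$ and write $g=g_l$, $q=q_l$, $p=gq$. Let $S_l=\{\gamma\in g\Gamma_q:r_\gamma<h^4\}$. For $\Re(s)>n$, the branches in question with index $l$ contribute
$$\sum_{\gamma\in S_l}\varphi_q|\gamma'|^s\big(\chi_lf-J_p(\chi_lf)\big)\circ\gamma\ +\ \sum_{\gamma\in S_l}\varphi_q|\gamma'|^s\big(J_p(\chi_lf)\big)\circ\gamma .$$

Let $\gamma=g\pi\in S_l$ and $r=r_\gamma$. Then $r_\pi\leq4r/r_g\leq4h^3\leq r_1$ for small $c_*$, so Proposition \ref{p:branch} (iii) applies. Thus $\gamma(\supp\varphi_q)$ lies within $O(r^{1/2})$ of $p\in\Lambda$. We have $r^{1/2}/h\leq r^{1/4}$, and $\|\chi_lf\|\lesssim\|f\|$ because $h\leq\rho$. Taylor's formula therefore gives
$$h^j\big|\nabla^j\big(\chi_lf-J_p(\chi_lf)\big)\big|\lesssim r^{(N-j)/4}\|f\|\quad\text{on }\gamma(\supp\varphi_q).$$
By Lemma \ref{l:one} and \eqref{N}, each term of the first sum has norm $O(r^{2n+1}\|f\|)$ for all $s\in\Omega_T$. We add this sum to $Z$.

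With $\mathcal P=J_p(\chi_lf)$, the second sum equals
$$\mathcal E_q(s)\big(|g'|^s\,\mathcal P\circ g\big)-\sum_{\gamma\in g\Gamma_q,\ r_\gamma\geq h^4}\varphi_q|\gamma'|^s\,\mathcal P\circ\gamma .$$
By Lemma \ref{l:cusp} this continues to $\Omega_T$. The coefficients of $\mathcal P$ are $O(h^{-N}\|f\|)$, we have $r_g\geq h$, and the subtracted sum has $O(h^{-4\delta})$ terms. So the bounds following \eqref{mob2} show that we obtain an operator of norm $O(h^{-C})$. Its rank is $O(1)$, and we add it to $F_*$. As there are $O(\rho^{-\delta})$ indices $l$, \eqref{Fs} remains valid.

Finally, by Proposition \ref{p:branch} (i), \eqref{sums} and $\delta\leq n$,
$$\|Z(s)\|\lesssim\sum_br_b^{2n+1}+\rho^{-\delta}\sum_{r_\gamma<h^4}r_\gamma^{2n+1}\lesssim\rho,\qquad\|L(s_0)\|\lesssim\sum_br_b^{n+1}\lesssim\rho .$$
This gives \eqref{small} for small $\rho_*$. The operator $A$ collects the finitely many Taylor coefficients used above.
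\end{proof}

\section{An abstract determinant estimate}\label{s:det}

Here $\|\cdot\|_{\Pi_2}$ denotes the $2$-summing norm. The following inequality combines the usual bound for a regularized determinant with bounds in terms of ranks.

\begin{thm}\label{thm:det}
Let $F_0,\dots,F_m$ be finite rank operators on a complex Banach space $X$ and let $F=\sum_\nu F_\nu$. If $t_0,\dots,t_m>0$ and $\sum_\nu t_\nu^2\leq1$, then
$$\log\big|\det(1+F)e^{-\tr F_0}\big|\leq\frac{\|F_0\|_{\Pi_2}^2}{2t_0^2}+\sum_{\nu=1}^m\rank(F_\nu)\log\Big(1+\frac{\|F_\nu\|}{t_\nu}\Big).$$
\end{thm}

\begin{proof}
Let $d_\nu=\rank F_\nu$. By (S2) we can write $F_\nu=B_\nu A_\nu$, where $A_\nu:X\to\ell_2^{d_\nu}$, $\|A_\nu\|_{\Pi_2}\leq\|F_\nu\|_{\Pi_2}$ and $\|B_\nu\|\leq1$. On $\mathcal H=\bigoplus_\nu\ell_2^{d_\nu}$ define $B(x_\nu)_\nu=\sum_\nu t_\nu B_\nu x_\nu$, and let $Af=(t_\nu^{-1}A_\nu f)_\nu$. Then $F=BA$, so $\det(1+F)=\det(1+AB)$. The Cauchy--Schwarz inequality gives $\|B\|\leq1$.

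Let $y_i$ be the rows of the matrix $AB$ and let $I_\nu$ index the rows of block $\nu$. These are the rows of $t_\nu^{-1}A_\nu B$. Hence, by (S1),
$$\sum_{i\in I_\nu}|y_i|^2\leq t_\nu^{-2}\|F_\nu\|_{\Pi_2}^2 .$$
Hadamard's inequality gives $\log|\det(1+AB)|\leq\sum_i\log|e_i+y_i|$. For $i\in I_0$ we use
$$\log|e_i+y_i|\leq\Re(y_{ii})+|y_i|^2/2,\qquad\sum_{i\in I_0}y_{ii}=\tr A_0B_0=\tr F_0 .$$
For $\nu\geq1$ with $d_\nu\neq0$, concavity and (S3) give
$$\sum_{i\in I_\nu}\log(1+|y_i|)\leq d_\nu\log\Big(1+\frac{\|F_\nu\|_{\Pi_2}}{t_\nu\sqrt{d_\nu}}\Big)\leq d_\nu\log\Big(1+\frac{\|F_\nu\|}{t_\nu}\Big).\qedhere$$
\end{proof}

\begin{rem}
It is essential that $d_\nu$ does not appear inside the logarithm. Otherwise we would lose a factor $\log T$ in Theorem \ref{thm1}.
\end{rem}

\section{Proof of Theorem \ref{thm1} and \ref{thm2}}\label{s:proof}

Resonances do not accumulate in $\mc$, and the non-real ones satisfy $\Re(s)\leq n/2$. So we may assume that $T$ is large and that $\sigma\leq n/2$. We take $\sigma'<\sigma$ and use the notation of Proposition \ref{p:split}.

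\subsection{Resonances and zeros}

\begin{prop}\label{p:count}
Let $F_0(s)$ be either $0$ or $\sum_{r_b\geq h}F_b(s)$. Suppose that a number $\Theta$ satisfies
$$\log\big|\det(1+GF(s))e^{-\tr GF_0(s)}\big|\leq\Theta,\qquad|\tr GF_0(s_0)|\leq\Theta$$
for all $s\in\Omega_T$ and all operators $G$ on $X$ with $\|G\|\leq2$. Then $\cN(\sigma,T)\lesssim\Theta$.
\end{prop}

\begin{proof}
Let $W=(1-Z)^{-1}$ and $B=WB_0$. Then $\|W(s)\|\leq2$, and
$$D(s)=\det(1-W(s)F(s))\,e^{\tr W(s)F_0(s)}=\det(1-AB(s))\,e^{\tr W(s)F_0(s)}$$
is holomorphic on $\Omega_T$, with $\log|D|\leq\Theta$. At $s=s_0$ we have
$$(1-WF)^{-1}=(1-L)^{-1}(1-Z)=1+(1-L)^{-1}F,\qquad\|(1-L)^{-1}\|\leq2 .$$
Hence $-\log|D(s_0)|\leq3\Theta$. Map $\Omega_T$ conformally onto the unit disk, sending $s_0$ to $0$. Jensen's formula shows that $D$ has $O(\Theta)$ zeros in $\{\sigma\leq\Re(s)\leq n/2,\ |\Im(s)-T|\leq1\}$. The constant does not depend on $T$, since the rectangles are translates of each other.

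It remains to show that the multiplicity of a resonance $s_1\in\Omega_T$ is at most the order of $s_1$ as a zero of $D$. For $s$ near $s_0$, \eqref{key} and \eqref{res} give
$$R(s;x,y)=(1-|y|^2)^sP_s\big(\psi\,(1-L(s))^{-1}f_{s,x}\big)(y),\qquad x\in K',\ y\in K .$$
The sum on the right is finite, and $(1-L)^{-1}=W+B(1-AB)^{-1}AW$. By analytic continuation we obtain, throughout $\Omega_T$,
$$R(s;x,y)=R_1(s;x,y)+V(s,y)^{\mathsf T}(1-AB(s))^{-1}U(s,x).$$
Here $R_1$ and the $\mc^m$-valued functions $U,V$ are holomorphic in $s$. Near $s_1$ the Smith normal form gives
$$(1-AB(s))^{-1}=E_1(s)\operatorname{diag}\big((s-s_1)^{-k_j}\big)E_2(s),$$
with holomorphic matrices $E_1,E_2$ and $\sum_jk_j$ equal to the order of the zero. The $j$th diagonal entry contributes at most $k_j$ products $u(x)v(y)$ to the residue. So the kernel of the residue, restricted to $K'\times K$, has rank at most $\sum_jk_j$.

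This restriction does not lower the rank. Indeed, the Laurent expansion of $(-\Delta-s(n-s))R(s)=1$ shows that a power of $-\Delta-s_1(n-s_1)$ annihilates the range of the residue. The range therefore consists of real analytic functions. The kernel is symmetric, so it has the form $\sum_iu_i(x)v_i(y)$ with linearly independent analytic $u_i$ and linearly independent analytic $v_i$. As $M$ is connected, these stay independent on $K'$ and $K$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

Take $\sigma'=\sigma-1$ and choose $\eta$ so small that
\begin{equation}\label{eta}
\kappa/2+4\eta(n+1)<\delta .
\end{equation}
Then also $(1-\eta)\delta>\kappa/2$. Choose $N$ as in \eqref{N}, fix $\rho=\rho_*$, and let $F_0=0$.

We apply Theorem \ref{thm:det} to the operators $GF_b$ and $GF_*$. The weights are $t_0=t_*=1/2$ and $t_b=c\,r_b^{(n+1)/2}$, with $c$ so small that $\sum_bt_b^2\leq1/2$. By \eqref{Fb} and \eqref{Fs},
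$$\log|\det(1+GF(s))|\leq Ch^{-\delta}\sum_br_b^{(1-\eta)\delta}\Big(1+\log\frac1{r_b}\Big)+Ch^{-\kappa/2-4\eta(n+1)}\log\frac1h .$$
Since $\rho$ is fixed, the elements $\gamma_b$ lie in a finite set and finitely many cosets $g\Gamma_q$. For $q$ of rank $k$, \eqref{par} and (G2) give $r_{g\pi_v\pi_0}\asymp(1+|v|)^{-2}$ for fixed $g$ and $\pi_0$. So $\sum_{\gamma\in g\Gamma_q}r_\gamma^t<\infty$ for $t>k/2$, and the sum over $b$ converges. By \eqref{eta}, the second term is $O(h^{-\delta})$ as well. Proposition \ref{p:count} now applies with $\Theta=CT^\delta$. \qed

\subsection{Proof of Theorem \ref{thm2}}

Take $\delta/2<\sigma'<\sigma$ and $\eta$ with $\eta\delta<2\sigma'-\delta$, and choose $N$ as in \eqref{N}. Let $\rho=h^\theta$ with $\theta\in(0,1)$. The assumptions of Proposition \ref{p:split} hold for large $T$. This time we put $F_0=\sum_{r_b\geq h}F_b$.

By (S1), (S3), \eqref{Fb}, Proposition \ref{p:branch} (i) and \eqref{sums},
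$$\|F_0(s)\|_{\Pi_2}\leq\sum_{r_b\geq h}(\rank F_b)^{1/2}\|F_b\|\lesssim h^{-\delta/2}\sum_br_b^{\sigma'+(1-\eta)\delta/2}\lesssim h^{-\delta/2}\rho^{\,\sigma'-(1+\eta)\delta/2}.$$
The trace of a finite rank operator is at most its rank times its norm. Hence
$$|\tr GF_0(s_0)|\lesssim h^{-\delta}\sum_br_b^{n+1}\lesssim h^{-\delta}\rho^{\,n+1-\delta}\leq h^{-\delta}\rho^{\,2\sigma'-\delta}.$$
We apply Theorem \ref{thm:det} to $GF_0$ and $GF_*$ with both weights equal to $1/2$. By \eqref{Fs} and Proposition \ref{p:count},
$$\cN(\sigma,T)\lesssim T^{\,\delta-\theta(2\sigma'-\delta-\eta\delta)}+T^{\,\delta-(1-\theta)\beta+4\eta(n+1)}\log T .$$
We choose $\theta=\beta/(\alpha+\beta)$, so that $\theta\alpha=(1-\theta)\beta=\alpha\beta/(\alpha+\beta)$. The theorem follows on taking $\sigma-\sigma'$ and $\eta$ small enough. \qed

If there are no cusps, the second term is absent and $\theta$ can be taken close to $1$. This gives the exponent mentioned after Theorem \ref{thm2}.

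\appendix
\section*{Appendix}
\setcounter{section}{1}
\setcounter{subsection}{0}
\setcounter{equation}{0}

\subsection{Geometrically finite groups}

For (G1) and (G2) see \cite{Bow}. The counting bound in (G3) is from \cite{Sul79}. The strict inequality goes back to Beardon; see \cite{DOP} for all dimensions.

\begin{enumerate}
\item[(G1)] There is a $\Gamma$-invariant family of disjoint open horoballs $H_p$, one at each parabolic fixed point $p$, such that $\Gamma$ acts cocompactly on the part of the convex hull of $\Lambda$ outside them.
\item[(G2)] Let $q$ be a parabolic fixed point with stabilizer $\Gamma_q$. There is a M\"obius map $\tau_q$ of $\mb$ onto the upper half-space, with $\tau_qq=\infty$ and $\tau_qH_q=\{\text{height}>1\}$, such that the following holds. The group $\tau_q\Gamma_q\tau_q^{-1}$ consists of Euclidean isometries preserving the height. It preserves a subspace $\mr^k$ of the boundary and acts cocompactly on it. The number $k\geq1$ is the \emph{rank} of $q$. The set $\tau_q(\Lambda\setminus\{q\})$ lies within bounded distance of $\mr^k$. Finally, $\Gamma_q$ has a subgroup $\{\pi_v:v\in\mathcal V\}$ of finite index with
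$$\tau_q\pi_v\tau_q^{-1}z=v+O_vz .$$
Here $\mathcal V\subset\mr^k$ is a lattice, and $v\mapsto O_v$ is a homomorphism into the orthogonal maps fixing $\mr^k$ pointwise.
\item[(G3)] We have $\kappa/2<\delta\leq n$, and $\#\{\gamma\in\Gamma:r_\gamma\geq r\}\lesssim r^{-\delta}$ for $r>0$.
\end{enumerate}
A dyadic summation of the last bound gives
\begin{equation}\label{sums}
\sum_{r_\gamma\leq r}r_\gamma^t\lesssim r^{t-\delta}\quad(t>\delta),\qquad\sum_{r_\gamma\geq r}r_\gamma^t\lesssim r^{t-\delta}\quad(t<\delta).
\end{equation}

\subsection{Summing operators}

For an operator $F$ between complex Banach spaces, $\|F\|_{\Pi_2}$ is the least constant such that
$$\sum_j\|Fx_j\|^2\leq\|F\|_{\Pi_2}^2\sup_{\|x'\|\leq1}\sum_j|x'(x_j)|^2$$
for all finite families $(x_j)$. The following facts can be found in \cite[Chapters 2 and 4]{DJT}.

\begin{enumerate}
\item[(S1)] $\|\cdot\|_{\Pi_2}$ is a norm, and $\|AFB\|_{\Pi_2}\leq\|A\|\,\|F\|_{\Pi_2}\|B\|$. Between Hilbert spaces it equals the Hilbert--Schmidt norm.
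\item[(S2)] (Pietsch factorization.) If $\|F\|_{\Pi_2}<\infty$, then $F=BA$, where $A$ maps into a Hilbert space, $\|A\|_{\Pi_2}\leq\|F\|_{\Pi_2}$ and $\|B\|\leq1$. If $F$ has finite rank, this Hilbert space can be taken of dimension $\rank F$: pass to the closure of the range of $A$, and then to the orthogonal complement of the kernel of $B$.
\item[(S3)] The identity of an $m$-dimensional normed space has $2$-summing norm $\sqrt m$. Hence $\|F\|_{\Pi_2}\leq(\rank F)^{1/2}\|F\|$.
\end{enumerate}
For a finite rank operator, $\det(1+F)$ is the product of the numbers $1+\lambda$ over the eigenvalues $\lambda$ of $F$, counted with algebraic multiplicity. It is multiplicative and satisfies $\det(1+BA)=\det(1+AB)$.

\end{document}
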